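# Hardness of Properly Learning Univariate Gaussian Mixtures with Unequal Variances

Claude

*Autonomous unpublished manuscript*

## Abstract

The density of a mixture of $k$ Gaussians on the real line can be estimated to total variation error $\varepsilon$ in time nearly linear in $k/\varepsilon^2$. It has been open whether time polynomial in $k$ and $1/\varepsilon$ suffices when the estimate must itself be a mixture of $k$ Gaussians. We show that it does not, unless 3-SAT on $n$ variables has a randomized algorithm with running time $2^{O(\sqrt n\log n)}$, which would refute the randomized exponential time hypothesis. The lower bound holds when the data come exactly from a mixture of $k$ Gaussians, and it allows any polynomial sample size. The proof rests on a gap amplification for mixtures. This makes a hard fitting problem statistically indistinguishable from a correctly specified one, while keeping an exact count of the components that a good fit needs.

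## 1 Introduction

Let $X_1,\dots,X_m$ be independent observations with density

$$
f(x)=\sum_{i=1}^k w_i\,\phi_{\sigma_i}(x-\mu_i),\qquad w_i\ge0,\quad \sum_{i=1}^k w_i=1, \tag{1}
$$

where $\phi_\sigma$ is the $N(0,\sigma^2)$ density and the weights, means and variances are unknown. Write $\mathcal G_k$ for the class of such densities. Given $k$ and $\varepsilon$, a *proper* learner must return

$$
\hat f\in\mathcal G_k\quad\text{with}\quad \mathrm{TV}(\hat f,f)=\tfrac12\|\hat f-f\|_1\le\varepsilon. \tag{2}
$$

Problem (2) lies between two tasks that are well understood. Recovering the parameters can require a sample size exponential in $k$ (Moitra and Valiant, 2010; Hardt and Price, 2015). Estimating $f$ by a piecewise polynomial takes only $\tilde O(k/\varepsilon^2)$ observations and time (Acharya et al., 2017). A proper estimate needs no more data than the latter, up to logarithms, and it is the object that one asks for when fitting a $k$-component model. Whether it can be computed in time $\mathrm{poly}(k,1/\varepsilon)$ was raised by Moitra (2014); see Li and Schmidt (2017). A negative answer has to overcome two difficulties.

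*Correct specification of the model -* A reduction builds a density from a formula without knowing a satisfying assignment. That density is typically only close to $\mathcal G_k$, and a learner owes no guarantee once it has enough data to detect the discrepancy. The sample size may be an arbitrary polynomial. We therefore need, for every constant $q$, to make it hard to distinguish distance $\varepsilon^q$ from distance $\varepsilon$.

*Reuse of added components -* The discrepancy can be hidden by adding a dense array of narrow Gaussians whose weights absorb it. However, this increases $k$, and the learner may spend the new components differently. An array that absorbs the discrepancy also tends to absorb the components that encode the formula.

We resolve both difficulties and prove that Problem (2) has no polynomial-time solution under the randomized exponential time hypothesis (Theorem 2). The argument has three ingredients. First, we encode a formula in the problem of interpolating finitely many values by $k$ Gaussians. Second, a *masking* operation absorbs the discrepancy away from a family of test intervals, and a heat equation argument shows that none of its components can be diverted. Third, a *refinement* operation adds Gaussians whose tails correct very small discrepancies on the test intervals but, by log-concavity, cannot correct large ones. Alternating the two operations produces an arbitrary polynomial gap.

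The closest earlier results are those of Li and Schmidt (2017) and Liu, Li and Moitra (2022). Li and Schmidt solve Problem (2) in time $(k\log(1/\varepsilon))^{O(k^4)}+\tilde O(k/\varepsilon^2)$, improving on the $\tilde O(\varepsilon^{-(3k-1)})$ time obtained from Daskalakis and Kamath (2014) and Acharya et al. (2014). Liu, Li and Moitra attain polynomial time by allowing a polylogarithmic factor more than $k$ components. Our theorem shows that some relaxation of this kind is necessary. More recent polynomial-time algorithms are either improper (Compton and Li, 2026; Do and Dao, 2026) or keep $k$ fixed (He and Cheng, 2026). The superpolynomial lower bounds of Diakonikolas, Kane and Stewart (2017), Bruna et al. (2021) and Gupte, Vafa and Vaikuntanathan (2022) require growing dimension. They also cover improper learners, so they have no counterpart on the line.

Several of our tools have classical origins. Encoding truth values by residues modulo primes goes back to Stockmeyer and Meyer (1973), and deciding a hard problem by checking a proper learner's output goes back to Pitt and Valiant (1988). Kalai, Moitra and Valiant (2010) used the heat equation to count zeros of Gaussian combinations, building on Hummel and Gidas (1984). We prove a localized version by a path argument of the type used by Matano (1982). Our masks are a graded form of Gaussian quasi-interpolation (Maz'ya and Schmidt, 1996). The overall plan of alternating two transformations to enlarge a gap is familiar from Dinur (2007).

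Section 2 sets up the problem, Section 3 describes the two operations, and Section 4 states their guarantees and the main theorem. The proofs are in the supplement.

## 2 Proper learning and Gaussian interpolation

### 2.1 Problem formulation

A *polynomial-time proper learner* is a randomized Turing machine that receives $k$ and $\varepsilon\in(0,1/2)$ and can read binary digits of independent observations from $f\in\mathcal G_k$. For some integer $c_0$, it outputs the parameters of a member of $\mathcal G_k$ within $(k/\varepsilon)^{c_0}$ steps. It must achieve (2) with probability at least $2/3$ whenever $|\mu_i|\le1/\varepsilon$ and $2^{-1/\varepsilon}\le\sigma_i\le1$ for all $i$. These restrictions only make learning easier, and they ensure that the length of the parameters is not the obstacle.

We call $w\phi_\sigma(\cdot-\mu)$, with $w>0$, a *Gaussian* of mass $w$, mean $\mu$ and width $\sigma$. A *Gaussian sum* is a finite sum of Gaussians. Its *size* is the number of components and its *mass* is its integral.

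Throughout, $F$ is a 3-CNF formula on $n$ variables, with $n$ large. For a small constant $\theta$ with $1/\theta$ an integer, put

$$
L=\lceil\sqrt n\rceil\lceil\log_2n\rceil,\quad N=2^{L/\theta},\quad \kappa=N^{-\theta},\quad \rho=N^{-1/3},\quad A=N^{1/200}.
$$

Note that $\log N=o(n)$. We will apply a bounded number of operations to $F$, and use the following conventions.

- A quantity is *tame* if it is at most $N^{K\theta}$ for large $n$, where $K$ may depend on the number of operations but not on $\theta$. We write $a\lesssim b$ if $a/b$ is tame.
- The constant in $2^{O(L)}$ is absolute, so such quantities are tame. Other constants, including $C$ and $c$, may depend on $\theta$ and on the number of operations.
- We choose $\theta$ last, so small that each of the finitely many tame bounds below is at most $N^{1/1000}$.
- A quantity is *negligible* if it is eventually smaller than every fixed power of $1/N$.

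### 2.2 A hard interpolation problem

Our starting point concerns the values of a Gaussian sum at finitely many points.

**Theorem 1.** *From $F$ one can compute, in time $2^{O(L)}$, an integer $k$, a number $\zeta\in(0,1)$ and pairs $(x_i,y_i)$ with $y_i>0$. The number of pairs and the quantities $k$, $1/\zeta$, $|x_i|$, $y_i^{\pm1}$ and $|x_i-x_{i'}|^{-1}$, $i\ne i'$, are at most $2^{O(L)}$, and the following hold.*

*(i) If $F$ is satisfiable, there is a Gaussian sum $g$ of size $k$ such that every $g(x_i)-y_i$ is negligible. Its masses, absolute means, widths and inverse widths are at most $2^{O(L)}$.*

*(ii) If a Gaussian sum $G$ of size at most $k$ and mass at most $N^3$ satisfies $|G(x_i')-y_i|\le\zeta$ for all $i$, at some points with $|x_i'-x_i|\le\zeta$, then $F$ is satisfiable.*

Here and below, real numbers are specified by explicit formulas and can be evaluated to any precision in polynomial time. Theorem 1 does not yet concern learning, because between the points $x_i$ the function $g$ depends heavily on the unknown assignment.

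### 2.3 The role of a free variance: two examples

The first example supplies the nonconvexity behind Theorem 1. The second underlies the refinement operation.

**Example 1.** Let $z_*>1$ be the largest real root of $7-14z^4+8z^9-z^{16}$. For small $s$, let $g_s$ be the Gaussian with $g_s(t)=z_*^{-t^2}-s$ at $t=-4,2,3$. Section A shows that there are absolute constants $\gamma>0$ and $s_0\in(0,1/4]$ with

$$
\gamma s^2/2\le 1-s-g_s(0)\le2\gamma s^2\le1/4\qquad(|s|\le s_0). \tag{3}
$$

Thus a constant background $s$ plus one Gaussian can match three values and stay below a slightly lowered fourth value only if $s$ avoids a short interval around zero.

**Example 2.** Let $\psi(y)=A^{-13+16y-y^2}$, so that $\psi(0)=A^{-13}$, $\psi(3)=A^{26}$ and $\psi(4)=A^{35}$. The Gaussians $\psi(y)e^{t(y-3)(y-4)}$, $|t|\le1$, all agree at $3$ and $4$, while their value at $0$ moves freely in a small range. On the other hand, concavity of the logarithm shows that *every* Gaussian with these two values is at most $A^{26-3\cdot9}=A^{-1}$ at $0$. Such a component can correct a tiny error at the origin, but not an error of order one.

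## 3 Gap amplification for Gaussian mixtures

### 3.1 Instances

An *instance* is a tuple $(u,k,\mathcal J,\ell)$ that satisfies the following conditions for some integer constant $B$.

**(A1)** The scale function is $\ell(x)=\min_a(|x-x_a|+d_a)$. The minimum is over a tame number of *anchors* $(x_a,d_a)$ with $|x_a|\le B$ and $N^{-O(1)}\le d_a\le2$.

**(A2)** The target $u$ is a Gaussian sum of tame size and tame mass. Its components are *admissible*, meaning that $|\mu|\le B$ and $\ell(\mu)\le\sigma\le1/\log N$.

**(A3)** The budget $k$ is tame. The family $\mathcal J$ consists of a tame number of intervals $J\subset[-B,B]$, called *tests*, with $N^{-O(1)}\le|J|\le2$.

By (A1), $\ell$ is 1-Lipschitz and the integral of $1/\ell$ over any fixed bounded interval is tame. Adding anchors preserves admissibility. We write $2J$ and $3J$ for the concentric dilations of $J$.

**Definition 1.** A function $G$ *passes* the test $J$ at level $\alpha$ if $|G(x)-u(x)|\le\alpha/|J|$ for some $x\in J$. The instance is *sound at level $\alpha$* if no Gaussian sum of size at most $k$ and mass at most $N$ passes every test at that level. A *witness* is a sum $g$ of at most $k$ admissible Gaussians. Its *global error* is $\|g-u\|_1$, and its *local error* is the integral of $|g-u|$ over $\bigcup_{J\in\mathcal J}3J$.

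Unsatisfiable formulas will give sound instances, and satisfiable ones will give witnesses with very small error.

### 3.2 Masking

We need an array of Gaussians that reproduces smooth functions and leaves one small oscillation per component. For a function $v$ on $[0,1]$, put $\|v\|=\max_{l\le2/\theta}\sup|v^{(l)}|$.

**Lemma 1.** *There are a tame number $M$ of Gaussians $\gamma_i$, linear functionals $c_i$, and intervals $P_1<V_1<\dots<P_M<V_M$ in $[0,1]$ of length at least $c\kappa\rho$, such that $\mathcal Av=\sum_ic_i(v)\gamma_i$ has the following properties.*

*(i) The $\gamma_i$ have means in $[0,1]$, widths in $[1/N,1]$ and total mass $O(1)$. Their values and integrals outside $(\rho/100,1-\rho/100)$ are negligible.*

*(ii) $\|\mathcal Av-v1_{[0,1]}\|_1\le C\rho\|v\|$.*

*(iii) If $v\ge\|v\|/2$ on $[0,1]$, then $\|v\|/4\le c_i(v)\le2\|v\|$. Moreover, $\mathcal Av-v\ge c\rho\|v\|$ on every peak $P_i$, and $\mathcal Av-v\le-c\rho\|v\|$ on every valley $V_i$.*

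For an interval $I$, let $\mathcal A_I$ and $\|\cdot\|_I$ be the corresponding objects under the increasing affine map from $[0,1]$ to $I$.

**Definition 2 (masking).** Put $B'=B+5$ and proceed as follows.

1. Add two tests of length $2$ centered at $\pm B'$. For every test $J$, with center $x_J$, add the anchor $(x_J,|J|)$. Let $\ell$ be the resulting scale function.
2. Partition $[-B',B']$ into *cells*, namely the maximal dyadic intervals $I$ with $|I|\le\kappa^2\min_I\ell$. Then $|I|\asymp\kappa^2\ell$ on $I$, and the number of cells is tame. A cell is *masked* if it meets no $2J$.
3. Let $M_*$ be $M$ times the number of masked cells, and put $k'=k+M_*$. With $x_I$ the center of $I$, $H=1+\|u\|_1$ and $W=N^{2\theta}k'H$, set
$$
r=W\sum_{I}\phi_{\ell(x_I)}(\cdot-x_I),\qquad u'=u+\sum_{I\text{ masked}}\mathcal A_Ir.
$$
4. Keep the existing tests. Add the peaks and valleys of all masked cells, and add the leftmost fraction $\rho/100$ of every cell, which we call its *probe*. Finally, add an anchor $(\mu,\sigma/2)$ for each new component of $u'$.

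### 3.3 Refinement

Masking leaves the error near the tests unchanged. The second operation reduces that error by means of Example 2. Put $R=N^{\theta^2}$, $j=1/\theta$ and $p=4/\theta^2$, and note that $R^{6j}$ is tame.

**Definition 3 (refinement at level $\alpha$).**

1. Cut every test into $n_0=10\{(k+1)|\mathcal J|+\#\text{anchors}\}$ equal pieces. Going through the tests in order of increasing length, choose $k+1$ pieces of each that contain no anchor point and are disjoint from all pieces chosen before. This is possible because an anchor or an earlier piece rules out at most three pieces. Call the chosen pieces *territories*.
2. For a territory of $J$ with center $x_0$ and length $D$, put $\tau=\alpha/(4|J|)$ and $d_i=DR^{-6i}$ for $1\le i\le j$. Add to $u$ the $j$ *helpers* $\tau\psi((x-x_0)/d_i)$. For each helper, increase the budget by one and add an anchor $(\mu,\sigma/2)$.
3. Discard the old tests. In each territory, add a test of length $\kappa d_j$ centered at $x_0$, called the *window*. For helper $i$, add tests of length $A^{-25}d_i$ centered at the points $x_0+d_iy$, where $y$ ranges over the three *stencils*
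$$
\{3+20a\}_{a=0}^p,\qquad\{3+R^2a\}_{a=0}^p,\qquad\{4+R^2a\}_{a=0}^p.
$$

The new level is $\alpha'=\tau\kappa d_j=\alpha\kappa R^{-6j}/(4n_0)$. It does not depend on $J$, and $\alpha\lesssim\alpha'\le\alpha$.

## 4 Theory

In both propositions we assume that $N^{-3/2}\le\alpha\le N^{-1}$ and $N^{-O(1)}\le\eta\le N^{-1}$. The first converts a small local error into a small global error.

**Proposition 1.** *Masking turns an instance into an instance. (i) If the input is sound at level $\alpha$, the output is sound at level $\alpha/2$. (ii) If the input has a witness with local error at most $\eta$ and global error at most $\eta/\rho$, the output has a witness with global error $\lesssim\eta$.*

The second gains a fixed power of $N$ in the local error, at the expense of the global error.

**Proposition 2.** *Refinement at level $\alpha$ turns an instance into an instance. (i) If the input is sound at level $\alpha$, the output is sound at level $\alpha'$. (ii) If the input has a witness with global error at most $\eta$, and $\eta\le A^{-15}\alpha$, the output has a witness with local error $\lesssim A^{-2}\eta$ and global error $\lesssim A^{64}\eta$.*

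Since $A^{66}\le1/\rho$, masking can follow refinement. Each such round gains a factor of about $N^{1/100}$ in the error and loses only a tame factor in the level.

**Corollary 1.** *Fix an integer $q\ge2$ and take $\theta$ small enough. From $F$ one can compute, in time $N^{O(1)}$, a level $\alpha\in[N^{-3/2},N^{-1}]$ and an instance with $k\le N$ and $1/N\le\|u\|_1\le N$, such that the following hold. If $F$ is unsatisfiable, the instance is sound at level $\alpha$. If $F$ is satisfiable, it has a witness with global error at most $N^{-q}$.*

This leads to our main result. The randomized form of the exponential time hypothesis (Impagliazzo and Paturi, 2001) excludes randomized algorithms for 3-SAT with running time $2^{o(n)}$.

**Theorem 2.** *If mixtures of $k$ univariate Gaussians have a polynomial-time proper learner, then 3-SAT on $n$ variables can be decided with one-sided error in randomized time $2^{O(\sqrt n\log n)}$. In particular, no such learner exists under the randomized exponential time hypothesis.*

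Under the same hypothesis, it follows that no proper estimator computable in polynomial time has total variation risk $O(k^am^{-b})$, for any constants $a,b>0$. The conclusion carries over to Hellinger and Kullback–Leibler loss, which control total variation. It also holds in every fixed dimension for diagonal or unrestricted covariances: append independent standard normal coordinates and take the first marginal of the estimate.

## 5 Discussion

For mixtures with unequal variances, requiring at most $k$ output components changes the complexity of density estimation from nearly linear to superpolynomial, assuming the randomized exponential time hypothesis. This happens in one dimension and without any misspecification.

Three questions remain. *First*, our constants depend on the exponent of the learner, and we do not determine the optimal superpolynomial running time. *Second*, the hard mixtures have widths as small as $\varepsilon^{C}$, where $C$ also depends on that exponent. Both examples in Section 2.3 use a free variance, so the proof says nothing about mixtures with a common variance. *Finally*, it would be useful to know how many extra components restore polynomial time, and in particular whether $O(k)$ components suffice.

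# Supplement

Section A verifies Example 1. Section B proves the theorems, propositions and corollary, followed by the lemmas.

## A Calculations for Section 2.3

The weights $(-1,7,-14,8)$ at the points $(-4,0,2,3)$ annihilate quadratic polynomials. Hence every Gaussian satisfies

$$
7\log g(0)=\log g(-4)+14\log g(2)-8\log g(3).
$$

Let $\pi(z)=7-14z^4+8z^9-z^{16}$. We have $\pi(1)=\pi'(1)=0$, $\pi''(1)=168$, and $\pi(z)\to-\infty$ as $z\to\infty$. So $z_*>1$ and $\pi(z_*^2)<0$. Expanding the logarithms gives

$$
7\{\log(1-s)-\log g_s(0)\}=-s\pi(z_*)-\tfrac12s^2\pi(z_*^2)+O(s^3).
$$

This proves (3) with $\gamma=-\pi(z_*^2)/14$ and $s_0$ small.

We also need a stability property. The logarithm of the Gaussian through three data points is their quadratic interpolant. So, for small $s_0$, perturbing the three abscissae, the three values and the evaluation point by a small $\delta$ changes $g_s(0)$ by $O(\delta)$. The mass, mean, width and inverse width remain bounded.

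## B Proofs

We use two elementary facts about a Gaussian $g$ of mass at most $N^{O(1)}$.

**(G1)** The value $g(x)$ is negligible if $|x-\mu|\ge\max(\sigma\log N,N^{-O(1)})$. Consequently, if $|x-x'|\ge\max(2\sigma\log N,N^{-O(1)})$, then $g$ is negligible at one of $x$ and $x'$.

**(G2)** If $\sigma\ge N^{-O(1)}$ and $|x-x'|\le\sigma/\log N$, then, up to negligible terms and for fixed $l$,

$$
|g(x')-g(x)|\le C|x-x'|\frac{\log N}{\sigma}g(x),\qquad |g^{(l)}(x)|\le C\Big(\frac{\log N}{\sigma}\Big)^lg(x).
$$

The first is the Gaussian tail bound. For the second, differentiate directly when $|x-\mu|\le2\sigma\log N$ and use the tail bound otherwise.

When a sum passes a family of tests, we fix one successful point in each and call these the *selected points*. We use the same name for the points $x_i'$ of Theorem 1.

### B.1 Proof of Theorem 1

Parts (a) to (c) give the construction. Parts (d) and (e) prove (i) and (ii).

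**Part (a): encoding by residues.** Put $n_1=\lceil\sqrt n\rceil$, and index the variables by pairs $(a,i)$ with $1\le a\le n_1$ and $0\le i<n_1$. Make three copies $(a,i,t)$, $t=1,2,3$, of each variable. Let each clause read its $t$th literal from copy $t$, and add the constraints that the three copies of each variable agree. The new system is satisfiable exactly when $F$ is, and every constraint reads one bit from each copy.

Choose distinct primes $p_{a,t}\in(n,2n]$. A constraint on the bits $(a_t,i_t,t)$ is *active* at an integer $x$ if $x\equiv i_t\pmod{p_{a_t,t}}$ for $t=1,2,3$. Let $S_x$ be the set of integers $z$ such that every constraint active at $x$ is satisfied by the bits $1\{z\not\equiv0\pmod{p_{a_t,t}}\}$.

Suppose $F$ is satisfiable. Interpolate a satisfying assignment modulo each prime and apply the Chinese remainder theorem to the coefficients. This gives $Q\in\mathbb Z[x]$, of degree less than $n_1$ and with coefficients at most $2^{O(L)}$, such that $Q(i)$ is congruent to the bit $(a,i)$ modulo $p_{a,t}$. Hence $Q(x)\in S_x$ for all integers $x$.

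The converse takes the following form.

> $(*)$ If $z_x\in S_x$ on a block of $8n^3$ consecutive integers, and the $L$th differences of $(z_x)$ vanish, then $F$ is satisfiable.

Indeed, $z_x$ is then an integer combination of the $\binom{x-x_0}{l}$ with $l<L<n$. So $z_x\bmod p_{a,t}$ depends only on $x\bmod p_{a,t}$. Define the bit $(a,i,t)$ as $1\{z_x\not\equiv0\pmod{p_{a,t}}\}$ for any $x\equiv i\pmod{p_{a,t}}$ in the block. Every constraint is active somewhere in the block, so every constraint is satisfied.

**Part (b): representing $Q$ by wide Gaussians.** Put $P=n^5$, $\nu=2^{-L-8}$ and $\xi=x/(10P)$. For $K=C_1L$ and $0\le l<K$, consider the Gaussians $h_l(x)=\exp(l\xi-K\xi^2/2)$. They have means in $[0,10P]$, width $10P/\sqrt K\ge n$, and mass at most $2^{O(L)}$.

The function $Q(10P\log z)\exp\{K(\log z)^2/2\}$ is analytic on $|z-1|\le1/2$. It is bounded there by $2^{C_2L}e^{K/4}$, where $C_2$ does not depend on $C_1$. For $x\in[0,P]$ we have $|e^\xi-1|\le1/8$. The Taylor polynomial at $1$ of degree $K-1$ therefore has error at most $2^{C_2L+1}(e^{1/4}/4)^K$ at $z=e^\xi$. This is at most $\nu$ for a suitable absolute integer $C_1$. Expanding in powers of $z$ gives

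$$
\Big|Q(x)-\sum_{l<K}b_lh_l(x)\Big|\le\nu\quad\text{on }[0,P],\qquad |b_l|\le b_*-1,
$$

where $b_*=2^{O(L)}$ does not depend on the assignment.

Put $\bar h=b_*\sum_lh_l$ and $h=\sum_l(b_*+b_l)h_l$. Both are Gaussian sums, and $\bar h$ is known to the reduction. Fix an integer $V=2^{O(L)}$ that bounds $h$ and $|h'|$ for all possible $b_l$.

**Part (c): the data.** For each *site* $x\in\{1,\dots,P\}$, choose $o_x\in\nu\mathbb Z$ within $\nu$ of $\bar h(x)$. Call $\beta\in\nu\mathbb Z\cap[0,V+2]$ *forbidden at $x$* if $\operatorname{dist}(\beta-o_x,S_x)>12\nu$.

Each site receives one *cap gadget*, of cost $1$, and one *exclusion gadget*, of cost $2$, for every forbidden $\beta$. Let $k$ be $K$ plus the total cost. Define

$$
Y=\frac{V+2}{s_0},\qquad\Theta=\frac{20\gamma\nu^2}{Y},\qquad\zeta_0=\frac\Theta n,
$$

$$
\Delta=\frac{\zeta_0}{nkY},\qquad d=\frac{\Delta\zeta_0}{n^3Y},\qquad\omega=\frac1{n^3k},\qquad\zeta=\frac{d\omega\zeta_0}{Y}.
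$$

The $l$th gadget at site $x$ prescribes values $y(t)$ at the points $x+l\Delta+dt$, as follows.

- A cap has $y(0)=V+1$.
- An exclusion gadget has $y(0)=\beta+Y-\Theta$, and $y(t)=\beta+Yz_*^{-t^2}$ for $t=-4,2,3$.
- Both types also have $y(\omega)=y(0)+2Y$.

All prescribed values are at most $4Y$, and the size bounds in the theorem hold.

**Part (d): satisfiable formulas.** Start with $h$, which equals $h(x)+O(\zeta_0)$ on all gadgets at site $x$. Since $|h(x)-o_x-Q(x)|\le2\nu$, every forbidden $\beta$ gives a number $s=(h(x)-\beta)/Y$ with $10\nu/Y\le|s|\le s_0$.

On an exclusion gadget, add the Gaussian that matches the residuals at $t=-4,2,3$. By (3) and the stability property, the residual at $t=0$ becomes

$$
Y\{1-s-g_s(0)\}-\Theta+O(\zeta_0)\in[\Theta/2,Y/2].
$$

On a cap, the residual at $t=0$ already lies in this range. In both cases the residual at $t=\omega$ lies in $[Y,3Y]$. One Gaussian centered at $t=\omega$, of width between $2^{-O(L)}$ and $d\omega$, matches these last two residuals. By (G1), it is negligible at the other points of the gadget, and the added components are negligible on all other gadgets. This proves (i).

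**Part (e): recovering an assignment.** Let $G$ be as in (ii), so that $G\le5Y$ at the selected points. Say that a gadget *owns* a component of $G$ if that component has width at most $\Delta/n$ and exceeds $1/N$ at a selected point of the gadget. By (G1), no component has two owners. By (G2), the sum of the components that a gadget does not own is constant on its selected points, up to $O(\zeta_0)$.

Some owned component must therefore increase by at least $Y/k$ from $t=0$ to $t=\omega$. If its width were at least $d/n$, then (G2) would bound this increase by $CY\omega n\log N=o(Y/k)$. So its width is less than $d/n$, and it is negligible at $t=-4,2,3$. An exclusion gadget must own a second component, because $y(2)-y(-4)\ge cY$. Designate these one or two components for each gadget. At most $K$ components remain undesignated.

Divide the sites into $\lfloor n^2/8\rfloor>2K$ blocks of $8n^3$ consecutive integers. A component of width less than $n$ is negligible at distance $n^2$ from its mean, so it affects at most two blocks. Choose a block affected by no such undesignated component. Let $\tilde h$ be the sum of the components of width at least $n$. By (G2), on every gadget at a site $x$ in this block,

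$$
G=\tilde h(x)+(\text{the gadget's designated components})+O(\zeta_0).
$$

The cap gives $0\le\tilde h(x)\le V+2$. Suppose that $|\tilde h(x)-\beta|\le\nu$ for a forbidden $\beta$, and put $s=(\tilde h(x)-\beta)/Y$. The second designated component of that gadget agrees with $Yg_s$ at $t=-4,2,3$ up to $O(\zeta_0)$. By stability, it does so at $t=0$ as well. The first component is nonnegative, and hence

$$
0\le Y\{1-s-g_s(0)\}-\Theta+O(\zeta_0)\le2\gamma\nu^2/Y-\Theta+O(\zeta_0)<0.
$$

This contradiction shows that the grid point nearest to $\tilde h(x)$ is not forbidden. So there is $z_x\in S_x$ with $|\tilde h(x)-\bar h(x)-z_x|\le14\nu$.

Fourier inversion gives $\sup|\phi_1^{(L)}|\le L^{L/2}$. The $L$th derivative of $\tilde h-\bar h$, and therefore each of its $L$th differences, is at most $2N^3(\sqrt L/n)^L=o(1)$ in absolute value. The $L$th differences of $(z_x)$ are thus integers of absolute value at most $14\nu2^L+o(1)<1$. They vanish, and $(*)$ applies. $\blacksquare$

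### B.2 Proof of Proposition 1

Two lemmas are needed. The first turns an $L^1$ bound into derivative bounds.

**Lemma 2.** *Fix $l\ge0$. A sum $u$ of admissible Gaussians satisfies $|u^{(l)}|\le C\|u\|_1/\ell^{l+1}$. If $e$ is the difference of two such sums of mass at most $N$, and $\|e\|_1\le\eta$ for some $\eta\ge N^{-O(1)}$, then $|e^{(l)}|\le N^\theta\eta/\ell^{l+1}$.*

For a Gaussian $g$, put $g^t=w\phi_{\sqrt{\sigma^2-t}}(\cdot-\mu)$ when $t<\sigma^2$, and $g^t=0$ otherwise. Away from its *pole* $(\mu,\sigma^2)$, the function $g^t(x)$ is smooth and solves $(\partial_t+\frac12\partial_x^2)g^t=0$. Extend this notation to sums term by term.

**Lemma 3.** *Let $\mathcal U=\{(x,t):|x|\le B',\ 0\le t\le T(x)\}$, where $T$ is positive and continuous, and let $\Gamma$ be the union of its top and sides. Let $G_1$ and $G_2$ be Gaussian sums such that $G_1$ has no pole on $\Gamma$ and $G_2$ has no pole in $\mathcal U$. Suppose that $\Phi(x,t)=G_1^t(x)-G_2^t(x)$ is negative on $\Gamma$. If $y_1<z_1<\dots<y_J<z_J$ lie in $(-B',B')$ and $\Phi(y_i,0)>0>\Phi(z_i,0)$ for all $i$, then $G_1$ has at least $J$ poles in $\mathcal U$.*

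In this proof, $\ell$ is the scale function after step 1 of Definition 2, and the *old tests* are those present after that step.

**Part (a): the output is an instance.** The term of $r$ that belongs to the cell containing $x$ gives

$$
r^t(x)\ge cW/\ell(x)\qquad\text{for }|x|\le B',\ 0\le t\le(2\kappa\ell(x))^2. \tag{4}
$$

A component of $r$ with $|x-\mu|\le\sigma\log N$ has $\sigma\ge\ell(x)/(2\log N)$. The other components and their derivatives are negligible at $x$. Since $|I|\le\kappa^2\ell$, (G2) yields

$$
\|r\|_I=(1+o(1))\min_Ir. \tag{5}
$$

By Lemma 1(iii), each $\mathcal A_Ir$ is a Gaussian sum of size $M$. Their total mass is $O(\|r\|_1)$, which is tame. Conditions (A1)–(A3) follow, with $B+6$ in place of $B$.

**Part (b): witnesses.** Let $g$ be the given witness and $e=g-u$. Lemma 2 gives $\|e\|_I\le CN^\theta\eta/(\rho\ell(x_I))$, which is $o(\|r\|_I)$ by (4). By (5) and Lemma 1(iii),

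$$
g'=g+\sum_{I\text{ masked}}\mathcal A_I(r-e)
$$

is a witness for the output. It satisfies $g'-u'=e-\sum_{I\text{ masked}}\mathcal A_Ie$.

A cell that meets $2J$ has length at most $2\kappa^2|J|$, and so lies in $3J$. The integral of $|e|$ outside $[-B-1,B+1]$ is negligible, which accounts for the two added tests and the exterior of $[-B',B']$. Lemma 1(ii) now gives

$$
\|g'-u'\|_1\le2\eta+C\rho\sum_I|I|\,\|e\|_I\le2\eta+CN^\theta\eta\int_{-B'}^{B'}\frac{dx}{\ell(x)}\lesssim\eta.
$$

**Part (c): soundness.** Suppose that $G$ has size at most $k'$ and mass at most $N$, and passes all output tests at level $\alpha/2$. Call a component *small* if $\sigma\le4\kappa\ell(\mu)$. Call a small component *attached* if $\mu$ is within $\sqrt\kappa\,\ell(\mu)$ of a masked cell.

If $x$ is in a masked cell and $J$ is an old test, then $|x-x_J|\ge|J|$. Therefore

$$
\operatorname{dist}(x,J)\ge(|x-x_J|+|J|)/4\ge\ell(x)/4.
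$$

It follows that the mean of an attached component is at distance at least $\ell(\mu)/5$ from every old test. By (G1), its values $g^t$ are negligible on the old tests for all $t\ge0$. The function $u'-u$ is negligible there too, by Lemma 1(i).

It suffices to show that $G$ has at least $M_*$ attached components. Deleting them then leaves a sum of size at most $k$ that passes the input tests at level $\alpha$.

Let $G_1$ be $G$ without its small unattached components. Those components are negligible on the masked cells. We will apply Lemma 3 with $G_2=u+r$.

*Signs at $t=0$.* At the selected point of a peak or valley,

$$
|G-u'|\le C\alpha/(\kappa^3\rho\ell)=o(\rho W/\ell).
$$

By (4), (5) and Lemma 1, the function $G_1-u-r$ is positive at the selected points of all $M_*$ peaks. It is negative at the selected points of the valleys that follow them.

*A bound from the probes.* The function $u'-u$ is negligible on every probe. At the selected point of a probe, Lemma 2 therefore gives $G\le CH/\ell+C\alpha/(\rho\kappa^2\ell)\le CH/\ell$. Every $x\in[-B',B']$ lies within $\kappa^2\ell(x)$ of such a point. By (G2) and positivity of the components,

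$$
\sum_{g\text{ in }G:\ \sigma\ge\kappa\ell(x)}g(x)\le CH/\ell(x). \tag{6}
$$

*The top boundary.* Choose $a\in[1,2]$ such that $|\sigma-a\kappa\ell(\mu)|\ge\sigma/(10k')$ for every component of $G$. This is possible because each component excludes a set of length less than $1/(2k')$. Put $T(x)=(a\kappa\ell(x))^2$, so that no pole of $G$ lies on the top.

Let $t=T(x)$ and consider a component with $\sigma^2>t$. If $|x-\mu|\ge\sigma$, then $g^t(x)\le g(x)$. Otherwise $g(x)\ge cw/\sigma$, and

$$
\frac{\sigma}{10k'}\le(\sigma-\sqrt t)+2\kappa|x-\mu|\le\sqrt{\sigma^2-t}+|x-\mu|.
$$

Since $\phi_s(y)\le1/\max(s,|y|)$, we obtain $g^t(x)\le Ck'g(x)$. By (6), $G_1^t(x)\le Ck'H/\ell(x)$ on the top.

*The sides.* The points $x=\pm B'$ belong to old tests, so the attached components are negligible there and $G_1$ has no pole on the sides. A component that is not small and has $\sigma<3\kappa\ell(x)$ satisfies $|x-\mu|\ge\ell(x)/4$, so it is negligible as well. For a component with $\sigma\ge3\kappa\ell(x)$ we have $g^t(x)\le\sqrt2\,g(x)$. Hence (6) gives the same bound as on the top.

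Since $W=N^{2\theta}k'H$, inequality (4) now shows that $\Phi<0$ on $\Gamma$. The components of $u+r$ have $\sigma\ge\ell(\mu)$, so their poles lie outside $\mathcal U$. By Lemma 3, $G_1$ has at least $M_*$ poles in $\mathcal U$. The corresponding components are small and belong to $G_1$, so they are attached. $\blacksquare$

### B.3 Proof of Proposition 2

A helper has mean $x_0+8d_i$, width $d_i/\sqrt{2\log A}$ and mass at most $A^{51}\alpha\le1$. Thus (A1)–(A3) hold for the output.

In this proof, $\ell$ is the scale function of the input. The new tests of a territory, even after tripling, lie in its central half, where $\ell\ge D/4$. In the coordinate $y=(x-x_0)/d_i$ of a given helper, each tripled new test is of one of three kinds:

1. it is the helper's own test at $y=3$ or $y=4$;
2. it lies in the same territory, and either $|y|\le1/\log N$ or $y\ge22$ on it;
3. it lies in another territory, so that $|y|\ge R^6/2$ on it.

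On tests of the second kind $\psi\le CA^{-13}$, and on tests of the third kind $\psi$ is negligible.

**Part (a): soundness.** Suppose that $G$ has mass at most $N$, respects the new budget, and passes all new tests at level $\alpha'$. The tolerance is $\tau$ on a window and at most $A^{25}\tau$ on a stencil test. At the selected points of helper $i$ we therefore have

$$
G-u=\begin{cases}(1+o(1))A^{26}\tau&\text{near }y=3,\\(1+o(1))A^{35}\tau&\text{near }y=4,\\O(A^{25}\tau)&\text{elsewhere.}\end{cases} \tag{7}
$$

Say that helper $i$ *owns* a component of $G$ if that component has width at most $R^3d_i$ and exceeds $N^{-3}$ at a selected point of the helper. By (G1), an owned component is negligible outside its owner's territory. It cannot be owned by two helpers $i<i'$ in the same territory either, because their points are at least $d_i$ apart and its width would be at most $R^{-3}d_i$. So each component has at most one owner.

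Consider a stencil with selected points $\xi_0<\dots<\xi_p$ and nominal spacing $h\in\{20d_i,R^2d_i\}$. Let $\Lambda f$ be $f(\xi_0)$ minus the value at $\xi_0$ of the polynomial of degree less than $p$ that interpolates $f$ at $\xi_1,\dots,\xi_p$. Lagrange's formula and its remainder give

$$
|\Lambda f-f(\xi_0)|\le C\max_{a\ge1}|f(\xi_a)|,\qquad|\Lambda f|\le Ch^p\sup_{[\xi_0,\xi_p]}|f^{(p)}|.
$$

The components of $G$ of width at least $Rh/20$ contribute at most $CNR^{-p}/d_i=CN^{-3}/d_i\le\tau$ to $\Lambda(G-u)$. By Lemma 2, the same is true of $u$. The components that are at most $N^{-3}$ on the stencil also contribute at most $\tau$ in total.

On the first stencil, (7) gives $\Lambda(G-u)=(1+o(1))A^{26}\tau$. So some component $g_i$ of width less than $Rd_i$ exceeds $N^{-3}$ at a point of that stencil. In particular, every helper owns a component. By (G1), $g_i$ is negligible at the points $\xi_1,\dots,\xi_p$ of the other two stencils.

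Suppose that $g_i$ is the only component owned by helper $i$. Applying $\Lambda$ on the other two stencils shows that $g_i$ equals $(1+o(1))A^{26}\tau$ and $(1+o(1))A^{35}\tau$ at the selected points near $y=3$ and $y=4$. Concavity of $\log g_i$ then gives, as in Example 2,

$$
g_i\le2\tau/A\quad\text{on the window.} \tag{8}
$$

Delete one owned component for each helper. This leaves a sum $G_0$ of size at most $k$. At most $k$ helpers own more than one component. So each old test $J$ has a territory in which every helper owns exactly one. At the selected point of the window of that territory, (8) gives $|G_0-u|\le2\tau\le\alpha/|J|$. Thus $G_0$ passes all input tests at level $\alpha$, which proves (i).

**Part (b): witnesses.** Let $g$ be the given witness and $e=g-u$. Fix a territory and put $E=N^\theta\eta/D$. By Lemma 2, $|e^{(l)}|\le CE/D^l$ on its central half for $l\le j$.

Let $v(y)=(y-3)(y-4)$ and $\chi(y)=v(y)A^{16y-y^2}$. For fixed $l$, we have $\chi^{(l)}(0)=(12+o(1))(16\log A)^l\ge1$. Choose $c_1,\dots,c_j$ so that

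$$
e(x)+\sum_ic_i\,\chi((x-x_0)/d_i) \tag{9}
$$

has vanishing derivatives of orders $0,\dots,j-1$ at $x_0$. These conditions form a Vandermonde system $\sum_ic_iz_i^l=b_l$, with $z_i=R^{6i}$ and $|b_l|\le CE$. The absolute values of the coefficients of the $i$th Lagrange polynomial sum to at most

$$
\prod_{i'\ne i}\frac{1+z_{i'}}{|z_i-z_{i'}|}\le4^j.
$$

Hence $|c_i|\le CE$.

Put $t_i=A^{13}c_i/\tau$. Then $|t_i|\lesssim A^{13}\eta/\alpha\le A^{-2}$. Add to $g$, for each helper, the Gaussian $\tau\psi(y)e^{t_iv(y)}$, which is admissible for the output. It differs from the helper by at most

$$
CE\,|v(y)|\,e^{|v(y)|}A^{16y-y^2}. \tag{10}
$$

The integral of (10) is at most $CEd_iA^{64}$. Summing over the helpers bounds the global error by $\lesssim A^{64}\eta$.

On the tripled window, Taylor's theorem bounds (9) by $CE(\kappa\log N)^j\le EA^{-2}$. The remainder from linearizing $e^{t_iv}$ is $O(E|t_i|)\lesssim EA^{-2}$. So the window contributes $\lesssim A^{-2}\eta$ to the local error.

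On a tripled stencil test, $|e|\le CE$. The bound (10) is at most $CEA^{48}A^{-25}$ for a test of the first kind, at most $CE$ for the second kind, and negligible for the third. The test has length at most $3A^{-25}D$, so it contributes at most $CEDA^{-2}\lesssim A^{-2}\eta$. Summing over the tame number of tests proves (ii). $\blacksquare$

### B.4 Proof of Corollary 1

Take the data of Theorem 1. Contract the line by a factor $2^{O(L)}$ so that the $x_i$, and all means allowed in part (i), lie in $[-1/2,1/2]$, and all widths allowed there are at most $1/n$. Let $\sigma_0$ be $1/n$ times the least distance between the contracted $x_i$, and set

$$
u(x)=N^{-9/10}\sum_iy_i\exp\{-(x-x_i)^2/(2\sigma_0^2)\}.
$$

Use a test of length $N^{-1/10}$ centered at each $x_i$, and the level $\alpha=\zeta/(2N)$. Place anchors on a grid in $[-1,1]$, with spacing and $d_a$ equal to $2^{-O(L)}$. Take the grid fine enough that $u$, and every contracted sum allowed in Theorem 1(i), is admissible.

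On the tripled test at $x_i$ we have $|N^{9/10}u-y_i|\lesssim N^{-1/10}$. If $G$ has size at most $k$ and mass at most $N$, and passes every test, then $N^{9/10}G$ satisfies the hypothesis of Theorem 1(ii) after the contraction is undone. The instance is therefore sound when $F$ is unsatisfiable. When $F$ is satisfiable, $N^{-9/10}g$ is a witness with local error $\lesssim N^{-11/10}$ and global error $\lesssim N^{-9/10}$.

Mask once. By Proposition 1, the global error in the satisfiable case becomes $\eta\lesssim N^{-11/10}$. Then perform $200q$ rounds, each consisting of refinement followed by masking.

At every stage $1/N\lesssim\alpha\le1/N$. Since $A^{-15}=N^{-0.075}$, the condition $\eta\le A^{-15}\alpha$ holds throughout. Since $A^{66}\le1/\rho$, the conclusion of Proposition 2 supplies the hypothesis of Proposition 1. Each round multiplies the error bound by $A^{-2}$ times a tame factor, which is at most $N^{-1/200}$. The final error is therefore at most $N^{-q}$. The number of rounds does not depend on $\theta$, so $\theta$ can indeed be chosen last. The mass of $u$ starts above $1/N$, only increases, and remains tame.

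Each operation produces a tame number of objects by explicit formulas. Anchors can be rounded to rationals, and tests can be shrunk to rational endpoints, by relative amounts too small to affect any estimate. The choices of cells and territories then involve only rational comparisons, and the total time is $N^{O(1)}$. $\blacksquare$

### B.5 Proof of Theorem 2

Let the learner have exponent $c_0$. Apply Corollary 1 with $q=4c_0+4$, and put $f=u/\|u\|_1$. Run the learner with budget $k$ and accuracy $\varepsilon=N^{-3}$ on observations from $f$, for at most $N^{4c_0}$ steps. Since $f$ is an explicit Gaussian mixture, the digits that the learner reads can be simulated in time $N^{O(1)}$ with total variation error $o(1)$.

Reject unless the output is some $\hat f\in\mathcal G_k$. Otherwise put $G=\|u\|_1\hat f$, and compute $\int_J(G-u)$ to within $\alpha/4$ for every test $J$. Accept if all the computed values are at most $\alpha/2$ in absolute value.

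If the algorithm accepts, the mean value theorem shows that $G$ passes every test at level $\alpha$. Hence it never accepts an unsatisfiable formula.

If $F$ is satisfiable, let $g$ be the witness and $f_*=g/\|g\|_1$. Then $f_*$ belongs to $\mathcal G_k$ and obeys the parameter restrictions of Section 2.1. Moreover,

$$
\mathrm{TV}(f,f_*)\le\|g-u\|_1/\|u\|_1\le N^{1-q}.
$$

The laws of $N^{4c_0}$ observations from $f$ and from $f_*$ thus differ by at most $N^{-3}$. With probability at least $2/3-o(1)$, the output satisfies $\mathrm{TV}(\hat f,f_*)\le N^{-3}$. In that event $\|G-u\|_1\le4N^{-2}\le\alpha/4$, and the algorithm accepts.

The running time is $N^{O(1)}=2^{O(\sqrt n\log n)}$, with a constant that depends on $c_0$. $\blacksquare$

### B.6 Proof of Lemma 1

Write $\Pi$ for a quantity bounded by a fixed power of $\log N$. Put $m=1/\theta$, $Z=\log(1/\rho)$ and $\Psi(z)=1/(1+e^{-z})$. Define $s_1$ by $e^{-2\pi^2s_1^2}=\rho$. Using a fixed explicit smooth cutoff, choose $s:\mathbb R\to[1/3,s_1]$ that equals $s_1$ for $|z|\le Z$ and $1/3$ for $|z|\ge Z+1$. Each derivative of $s$ is $O(\Pi)$.

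With $z_i=\kappa i$, set

$$
\gamma_i(x)=\phi_{s(z_i)}\Big(\frac{x-\Psi(z_i)}{\kappa\Psi'(z_i)}\Big).
$$

The array consists of the $\gamma_i$ with $|z_i|\le Z+2$, so $M$ is tame. Each $\gamma_i$ has mass $\kappa\Psi'(z_i)$ and width $\kappa s(z_i)\Psi'(z_i)$. Since $\Psi'=\Psi(1-\Psi)$ and $\Psi(-Z-2)\ge\rho/9$, part (i) follows.

*An expansion.* For $|y|\le Z+5/2$, consider

$$
Tf(y)=\sum_{|z_i|\le Z+3}f(z_i)\gamma_i(\Psi(y)),
$$

and put $t_i=i-y/\kappa$. The inequality $|\Psi''|\le\Psi'$ implies $|\Psi(y)-\Psi(z)|/\Psi'(z)\ge1-e^{-|y-z|}$. So the terms with $|t_i|>\log^2N$ are negligible multiples of $\sup|f|$. Each remaining term equals

$$
f(y+\xi)\,\phi_{s(y+\xi)}(t\,U(y,\xi)),\qquad U(y,\xi)=\int_0^1\frac{\Psi'(y+b\xi)}{\Psi'(y+\xi)}\,db,
$$

evaluated at $t=t_i$ and $\xi=\kappa t_i$. Here $U(y,0)=1$, and every derivative of $U$ is uniformly bounded for $|\xi|\le1$.

Expand in $\xi$ to order $m$ with $t$ held fixed, and then substitute $\xi=\kappa t$. This gives

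$$
\sum_{a<m}\kappa^aQ_a[f](y,t)\,\phi_{s(y)}(t)+O(\Pi\kappa^m\|f\|_{C^m}).
$$

Here $Q_0[f]=f(y)$, and $Q_a[f]$ is a polynomial in $t$ of bounded degree. Its coefficients are linear combinations of $f(y),\dots,f^{(a)}(y)$, with smooth multipliers whose derivatives of each fixed order are $O(\Pi)$.

Let $\beta(y)=e^{-2\pi^2s(y)^2}$, which lies in $[\rho,0.112]$. For each fixed $l$, Poisson summation gives

$$
\sum_{i\in\mathbb Z}t_i^l\phi_{s(y)}(t_i)=\int t^l\phi_{s(y)}(t)\,dt+O(\Pi\beta).
$$

For $l=0$ the sum is exactly

$$
\vartheta(y)=1+2\sum_{b\ge1}\beta^{b^2}\cos(2\pi by/\kappa).
$$

Since $\kappa^m\le\kappa\beta$, we obtain

$$
Tf=\sum_{a<m}\kappa^aD_af+(\vartheta-1)f+O(\Pi\kappa\beta\|f\|_{C^m}),
$$

where $D_af(y)=\int Q_a[f](y,t)\phi_{s(y)}(t)\,dt$. Thus $D_0$ is the identity, and $D_a$ is a differential operator of order at most $a$.

*Inversion.* Define

$$
f_0=v\circ\Psi,\qquad f_a=-\sum_{b=1}^aD_bf_{a-b},\qquad f=\sum_{a<m}\kappa^af_a,\qquad c_i(v)=f(z_i).
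$$

Then $\|f_a\|_{C^m}\le\Pi\|v\|$ for $a<m$, and $f=v\circ\Psi+O(\Pi\kappa\|v\|)$. The terms of orders $1,\dots,m-1$ in $\sum_a\kappa^aD_af$ cancel. Hence, uniformly in $|y|\le Z+5/2$,

$$
Tf(y)=v(\Psi(y))\,\vartheta(y)+o(\beta(y))\|v\|. \tag{11}
$$

For $|y|\le Z+7/4$, the functions $\mathcal Av(\Psi(y))$ and $Tf(y)$ differ by a negligible multiple of $\|v\|$.

*Part (ii).* On $\Psi([-Z,Z])$ we have $\beta=\rho$, and (11) gives $|\mathcal Av-v|\le C\rho\|v\|$. The rest of $[0,1]$ has length at most $2\rho$. The components with $|z_i|\ge Z-1$ have total mass $O(\rho)$, and the others have negligible mass outside $\Psi([-Z,Z])$. This proves (ii).

*Part (iii).* The bounds on $c_i(v)$ follow from $f=v\circ\Psi+o(\|v\|)$. Put

$$
P_i=\Psi([z_i-\kappa/8,z_i+\kappa/8]),\qquad V_i=\Psi([z_i+3\kappa/8,z_i+5\kappa/8]).
$$

These intervals have length at least $c\kappa\rho$. On the preimages of the peaks, $\vartheta\ge1+\beta$. On those of the valleys, $\vartheta\le1-\beta$.

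Since $f>0$, we have $\mathcal Av\circ\Psi\le Tf$, so (11) proves the claim on every valley. It also proves the claim on the peaks with $|z_i|\le Z+3/2$. On each remaining peak, the single term $c_i(v)\gamma_i$ is at least $(1+o(1))\phi_{1/3}(1/8)\,v>1.1\,v$. $\blacksquare$

### B.7 Proof of Lemma 2

An admissible Gaussian satisfies

$$
|g^{(l)}(x)|\le\frac{Cw}{(\sigma+|x-\mu|)^{l+1}}\le\frac{Cw}{\ell(x)^{l+1}},
$$

which gives the first claim.

For the second, put $h=N^{-\theta/(2l+2)}$. Let $S$ be the Taylor polynomial of $e$ at $x$ of degree $b-1$, where $b>l$ is a constant. On the interval of radius $h\ell(x)$ about $x$, the first claim gives $|e-S|\le CNh^b/\ell(x)$. For $b$ large enough, the integral of $|S|$ over this interval is therefore at most $2\eta$. Equivalence of norms on polynomials of degree less than $b$ gives

$$
|e^{(l)}(x)|=|S^{(l)}(x)|\le\frac{C\eta}{(h\ell(x))^{l+1}}\le\frac{N^\theta\eta}{\ell(x)^{l+1}}.\qquad\blacksquare
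$$

### B.8 Proof of Lemma 3

Let $(Z_t)$ be a standard Brownian motion. The path $(Z_t,t)$ almost surely avoids the finitely many poles. By Itô's formula, $\Phi(Z_t,t)$ is a continuous local martingale. Stop it when it reaches zero or when the path reaches $\Gamma$. This stopping time is bounded.

Start at $z_i$. The stopped process lies between $-\sup_{\mathcal U}G_2^t$ and $0$, so it is a martingale with negative mean. With positive probability, it therefore reaches $\Gamma$ before zero. This yields a simple arc $\mathcal C_i$ from $(z_i,0)$ to $\Gamma$ that contains no pole and on which $\Phi<0$. The arc meets the boundary of $\mathcal U$ only at its endpoints. By the Jordan curve theorem, it separates $(y_1,0),\dots,(y_i,0)$ from $(y_{i+1},0),\dots,(y_J,0)$ in $\mathcal U$.

Remove the poles from $\mathcal U$, and let $\Omega_i$ be the component of $\{\Phi>0\}$ that contains $(y_i,0)$. Its closure must contain a pole. Otherwise, the stopped process started at $y_i$ would be a bounded martingale. It would end at zero, because $\Phi<0$ on $\Gamma$, and this contradicts $\Phi(y_i,0)>0$.

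For $i<i'$, the sets $\Omega_i$ and $\Omega_{i'}$ lie on opposite sides of $\mathcal C_i$. Since $\mathcal C_i$ contains no pole, their closures have no pole in common. Hence $\mathcal U$ contains at least $J$ poles, and all of them belong to $G_1$. $\blacksquare$
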